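# Rigidity of two-sided SRB measures with zero Lyapunov exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a $C^\infty$ diffeomorphism of a closed manifold and an ergodic measure that satisfies Pesin's entropy formula in both time directions. Any number of Lyapunov exponents may vanish, and no dominated splitting is assumed. We prove that the measure is an integral of absolutely continuous measures on $C^\infty$ submanifolds which contain short $su$-paths to infinite order. In particular, either these paths lie on a hypersurface to infinite order at almost every point, or the measure is absolutely continuous and Kolmogorov up to a period. The same classification holds fiberwise for smooth skew products over an arbitrary base.

The main tools are a Lie algebra of formal vector fields in the neutral direction, an aperiodicity estimate for $su$-loops, and a Poincaré inequality for the Hellinger distance.

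## 1. Introduction and main results

For a smooth Anosov diffeomorphism, an invariant measure that is absolutely continuous along both invariant foliations is absolutely continuous [LiS72]. Ledrappier proved the same for measures without zero exponents [Le84]. With zero exponents the statement fails: take the product of a hyperbolic toral automorphism and a zero-entropy map with a singular invariant measure. One expects absolute continuity to spread from the stable and unstable manifolds to the neutral directions that they generate. Such a step is central to the work of Dong and Qiao on measures of maximal entropy of skew products [DQ26]. In this paper we establish it for all $C^\infty$ systems.

Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold $M$, and let $\mu$ be an ergodic invariant probability measure. Write $E^s\oplus E^c\oplus E^u$ for the splitting into negative, zero and positive exponents. We call $\mu$ **two-sided SRB** if its conditional measures on the Pesin manifolds $W^s$ and $W^u$ are absolutely continuous. By [LY85], this is equivalent to
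$$h_\mu(f)=\sum_i\max\{\chi_i,0\}=\sum_i\max\{-\chi_i,0\},$$
where the exponents $\chi_i$ are counted with multiplicity.

Let $\mathcal H$ be the **Hopf partition**. It generates the $\sigma$-algebra of sets that are, mod $0$, both unions of stable leaves and unions of unstable leaves. By [LY85, Theorem B], it is the Pinsker partition. Its conditional measures are denoted by $\mu^{\mathcal H}_x$.

### 1.1 Main theorem

**Definition 1.1.** The **$su$-walk** of size $r$ from $x$ is the random sequence $x_0=x,x_1,\dots$ in which $x_{i+1}$ is uniform in the $r$-ball about $x_i$ in $W^u(x_i)$ for even $i$, and in $W^s(x_i)$ for odd $i$. It is killed if it meets a nonregular point. A $C^\infty$ submanifold $A\ni x$ **traps at $x$** if, for all $k$ and $N$,
$$\lim_{r\to0}\mathbb P\bigl(d(x_k,A)\le r^N\bigr)=1 .$$
A **sheet measure** is a finite measure that is absolutely continuous with respect to the volume of a $C^\infty$ submanifold which traps at almost every point of the measure.

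**Theorem 1.1 (Classification).** *If $\mu$ is two-sided SRB, then almost every $\mu_x^{\mathcal H}$, and hence $\mu$ itself, is an integral of sheet measures.*

**Theorem 1.2 (Dichotomy).** *If $\mu$ is two-sided SRB, at least one of the following holds.*

1. *At almost every point some hypersurface traps.*
2. *$\mu$ is absolutely continuous, and $\mathcal H$ is finite. Thus $f$ permutes the atoms of $\mathcal H$ cyclically, and the return map to each atom is a K-automorphism.*

The failure of (1) is a form of Hörmander's bracket condition that makes sense for Pesin laminations.

**Corollary 1.3.** *Let $\mu$ be two-sided SRB. If $E^s\oplus E^u$ contains, almost everywhere, the values of a bracket-generating family of smooth vector fields, then (2) holds.*

Theorem 1.2 also applies to almost every ergodic component of an invariant volume. Such a component therefore has positive volume unless it satisfies (1). This extends Pesin's theorem on ergodic components [Pe77] to zero exponents.

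Trapping is an infinite-order condition. We do not claim that the sheets contain open pieces of stable leaves. We also do not address finite smoothness, or whether topological accessibility excludes (1).

### 1.2 Skew products and fiberwise rigidity

Let $\theta$ be a Borel automorphism of a standard Borel space $\Omega$. Consider a measurable skew product
$$f(\omega,y)=(\theta\omega,f_\omega y),\qquad \sup_\omega\|f_\omega^{\pm1}\|_{C^k}<\infty\ \text{ for every }k. \tag{1.1}$$
Exponents, leaves, walks and volumes now refer to the fibers. A single diffeomorphism is the case where $\Omega$ is a point.

**Theorem 1.4.** *Theorem 1.1 holds for (1.1). Moreover, either (1) holds, or almost every fiber measure is absolutely continuous and has finitely many Hopf atoms.*

This includes the maps $(\theta\omega,\rho_{\tau(\omega)}y)$ of [DQ26] when the $\mathbb R^k$-action $\rho$ is $C^\infty$. Suppose that $\rho$ preserves a volume $m$ and that $\mu_\Omega\times m$ is ergodic. Then $\mu_\Omega\times m$ is the only ergodic two-sided SRB lift of $\mu_\Omega$ that can violate (1).

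### 1.3 Relation to previous work

For diagonalizable translations on homogeneous spaces, maximal entropy forces invariance under the group generated by the two horospherical subgroups [MT94]. Theorem 1.1 is a nonlinear counterpart.

Katok and Rodriguez Hertz [KR10, Theorem 5.2] allow zero exponents along a smooth isometric foliation, on which the conditional measures are assumed to be Lebesgue. For partially hyperbolic maps with a center foliation, absolute continuity along the center has been obtained from the invariance principle [AV10]; see [MP25, Theorem 7.10]. Proposition 6.1 of [DQ26] assumes accessibility of the averaged fiber map. Its proof treats the union of the stable plaques through an unstable plaque as a smooth submanifold. In general this union is only Hölder, and we do not use that argument.

The factorization method of Katz [Ka23] and of Brown, Eskin, Filip and Rodriguez Hertz [BEFR25] turns quantitative nonintegrability into additional invariance in expanding directions. In dimension three, Eskin, Potrie and Zhang [EPZ23] showed that the alternative is joint integrability to every order. Our alternative (1) is modeled on theirs, but our new directions are neutral and include brackets of every length.

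We also borrow several ideas: fake center foliations [BW10], nonstationary normal forms [KS17], the templates of [TZ23, EPZ23], Bowen balls with shrinking radii [BR24], and Journé's interpolation argument [Jo88].

**Organization of the paper.** Section 2 builds smooth models of the laminations. Section 3 proves the aperiodicity estimate. Section 4 constructs the trapping manifolds. Section 5 proves their coherence along leaves and the Poincaré inequality. Section 6 applies the inequality to the measure, and Section 7 assembles the sheets.

## 2. Charts and slabs

We work with (1.1) throughout, and give $\Omega$ a compact metric topology compatible with its Borel structure. Points joined by leaves or compared in a chart lie in one fiber. Fix $\lambda>0$ such that all nonzero exponents have modulus greater than $3\lambda$. A positive measurable function $\ell$ is *tempered* if $\frac1n\log \ell(f^nx)\to0$ as $n\to\pm\infty$, almost everywhere.

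We use standard Pesin theory [BP07, LS82], which holds equally for skew products [LQ95, BR17]. There is a measurable partition $\xi^u$ whose atom at almost every point is a bounded neighborhood of that point in its unstable leaf, and such that the partitions $\xi_n^u=f^{-n}\xi^u$ refine to points. Similarly we have $\xi^s$ and $\xi^s_n=f^n\xi^s$. Write $\mu^u_x,\mu^s_x$ for the conditional measures on $\xi^u,\xi^s$. Statements about $W^u$ are also used with time reversed.

A *block* is a compact set on which countably many prescribed measurable objects are continuous and countably many prescribed limits are uniform. By the theorems of Lusin and Egorov, countably many disjoint blocks cover almost every point. Fix a block $\Lambda$ for the objects of Lemmas 2.1, 3.1 and 3.2, for all integer values of their parameters, and for the Birkhoff averages of the sets $\Gamma$ in Lemma 3.2. We may assume that on $\Lambda$:

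- local leaves have uniform size and bounded derivatives of every order;
- local unstable leaves contract backward at the rate $Ce^{-\lambda n}$, and $\operatorname{diam}\xi^u_n\le Ce^{-\lambda n}$ for large $n$;
- $E^s,E^c,E^u$ are $\alpha$-Hölder, with $0<\alpha\le1/5$.

The notation $O(r^\infty)$ means $O(r^N)$ for every $N$. We use two elementary facts.

**(E1)** Let a polynomial of bounded degree be bounded on a set that is $o(1)$-close to a set of fixed positive measure in a bounded region. Then its coefficients are bounded.

**(E2)** Let a function with bounded derivatives be $O(r^S)$ on an $r$-ball, or on a fixed proportion of it. Then its derivatives of order $k$ are $O(r^{S-k})$ on the ball. This follows from (E1) and Taylor's formula.

### 2.1 Normal coordinates

**Lemma 2.1.** *At almost every $y$ there are smooth coordinates $(s_y,c_y,u_y)$, adapted to $E^s\oplus E^c\oplus E^u$, with tempered size and tempered $C^k$ norms for every $k$. In them $f=(f^s,f^c,f^u)$, and the following functions are flat at $0$:*
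$$f^u(s,c,0),\quad f^s(0,c,u),\quad f^c(s,c,0)-f^c(0,c,0),\quad f^c(0,c,u)-f^c(0,c,0).$$

*Proof.* Start with exponential coordinates and orthonormal frames of the three spaces. Remove the unwanted monomials degree by degree. Conjugation by $\mathrm{id}+h_y$, with $h_y$ homogeneous, changes the term of the same degree by $A_yh_y-h_{fy}\circ A_y$, where $A_y$ is the linear part. The cocycle $h\mapsto Ah\circ A^{-1}$ preserves each of the four types of unwanted monomials. Its exponents are positive on the first and third types and negative on the other two. So each equation is solved by an exponentially convergent series with tempered sum. Finally take a Borel sum, with the cutoff radius in each degree inversely proportional to one plus the size of that term. Each $C^k$ norm is then bounded by a polynomial in finitely many tempered quantities. ∎

For $y\in\Lambda$, the *plaques*
$$\Sigma_y^+=\{u_y=0\},\qquad \Sigma^-_y=\{s_y=0\}$$
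are foliated by the level sets of $c_y$. We call these level sets their *leaves*.

### 2.2 Slabs

Fix $x\in\Lambda$, write $(s,c,u)$ for its coordinates, and let $r$ be small. Put $B=B(x,Rr)$. Every statement below holds for each fixed $R$, and we enlarge $R$ finitely many times without comment. Given $T$, put
$$n_r=\lceil T\log(1/r)\rceil,\qquad \delta=r^{\lambda T/3}.$$
Along the orbit of a point of $\Lambda$, tempered quantities are $r^{-o(1)}$ for $|i|\le n_r$. Choose $\eta>0$ much smaller than $\lambda$ and $1/T$. In Lyapunov norms, the linear part of $f$ expands $u$ by $e^{2\lambda}$, contracts $s$ by $e^{-2\lambda}$, and changes $c$ by at most $e^{\eta}$. On the $r^{1/3}$-ball, $Df$ is $r^{1/3-o(1)}$-close to its linear part.

Embed $M$ in a Euclidean space, and take a random translate of the cubical grid of side $r^{1/2}$. A *forward slab* is a class of points with the same itinerary for $0\le i\le n_r$. *Backward slabs* use $-n_r\le i\le0$. A slab is *marked* if it meets $\Lambda\cap B$. A point is *safe* if its orbit stays $r^{3/4}$ away from the walls for $|i|\le n_r$. A given point is unsafe with probability at most $r^{1/5}$.

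**Lemma 2.2.** *Let $P$ be a forward slab and $y,y'\in P\cap\Lambda\cap B$. Then $P\cap B$ lies within $C\delta$ of $\Sigma^+_y$. Inside $B$, the set $W^s_{loc}(y')$, and also each leaf of $\Sigma^+_{y'}$, lies within $C\delta$ of a single leaf of $\Sigma_y^+$.*

*Proof.* Suppose that $d(f^iz,f^iy)\le Cr^{1/2}$ for $0\le i\le n_r$, and let $(s_i,c_i,u_i)$ be the coordinates of $f^iz$ along the orbit of $y$. Lemma 2.1 gives $|u_{i+1}|\ge e^\lambda|u_i|-O(r^\infty)$. Hence $|u_i|\le e^{-\lambda(n_r-i)}+O(r^\infty)$, which proves the first assertion.

Let $z'$ be a second such point, with $d(f^iz,f^iz')\le e^{-\lambda i}$ for $0\le i\le n_r$. For $i\le n_r/2$, Lemma 2.1 gives
$$|c_{i+1}-c'_{i+1}|\ge e^{-2\eta}|c_i-c_i'|-e^{-\lambda n_r/2}.$$
Iterating up to time $n_r/2$ gives $|c_0-c_0'|\le\delta$.

Two points of $W^s_{loc}(y')\cap B$ satisfy these hypotheses. So do two points of one leaf of $\Sigma^+_{y'}$. Indeed, along the orbit of $y'$ their $u$-coordinates and the difference of their $c$-coordinates remain $O(r^\infty)$. Their $s$-coordinates contract, and their distance to $f^iy'$ stays below $r^{0.9}$. ∎

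A *$u$-disc* is a local unstable leaf through a point of $\Lambda\cap B$. Near $B$ it is a graph $u\mapsto D(u)$ of slope $O(r^\alpha)$. Fix a smooth bump function $\chi_0$, equal to $1$ on the unit ball and supported in its double. Let $\mathsf m_D$ be the probability measure on $D$ with density proportional to $\chi_0(u/r)$. For the discs through $x$ write $\mathsf m_x^u$ and $\mathsf m_x^s$.

**Lemma 2.3.** *Let $P$ be a marked forward slab and let $D,D'$ be $u$-discs. On the set of $u$ for which $D(u)$ is a safe point of $P\cap B$, there is an injective smooth map $h$ with*
$$D'(h(u))\in P,\qquad |h(u)-u|\le Cr^{1+\alpha},\qquad \operatorname{Jac}h=1+O(r^\alpha).$$

*Proof.* Use the charts along the orbit of a point of $P\cap\Lambda\cap B$. Iterate the parts of $D$ and $D'$ over $|u|\le r^{2/5}$, cutting back to this range after each step. By the graph transform, the results are graphs of slope at most $1$ over the whole range, contained in the $r^{1/3}$-ball.

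Match $z\in D\cap P$ with the point $z'\in D'$ that has the same $u$-coordinate at time $n_r$. At each step the Jacobians of the two graph maps, in the coordinate $u$, have ratio $1+r^{1/3-o(1)}$. This gives the Jacobian estimate.

The cone $|u|\le r^{1/4}|(s,c)|$ is backward invariant, so it contains $f^iz-f^iz'$ for all $i\le n_r$. At time $0$ this gives $d(z,z')\le Cr$ and the bound on $h(u)-u$. It then gives $d(f^iz,f^iz')\le r^{0.9}$ for $i\le n_r$. Since $z$ is safe, $z'\in P$. ∎

Applying the lemma in both directions, we obtain
$$\sum_{P\text{ marked}}|\mathsf m_D(P)-\mathsf m_{D'}(P)|\le C\bigl(r^\alpha+\mathsf m_D(\text{unsafe})+\mathsf m_{D'}(\text{unsafe})\bigr).\tag{2.1}$$
The lemma also implies the following.

**(2.2)** Let a subset of $\Lambda\cap D$ fill a proportion $1-o(1)$ of $D\cap B$. With probability $1-o(1)$, a random point of $D'\cap\frac12B$ shares its forward slab with a point of this subset.

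## 3. Polynomial functions on leaves

The plaques depend only Hölder continuously on their base points. We show that smooth functions of their jets nevertheless have expansions in finite-dimensional invariant spaces.

### 3.1 Expansions

Fix $J$. The map $\phi\mapsto\phi\circ f^{-1}$ induces a bounded invertible cocycle on the $J$-jets at $y$ of functions vanishing at $y$. Let $F_y^{<0},F_y^{\le0},F_y^{>0},F_y^{\ge0}$ be the sums of its Oseledets spaces with the indicated signs. Let $\tilde y$ be $y$ together with these four subspaces. It is a point of a compact Grassmann bundle $\tilde M$, on which $f$ induces a smooth map $\tilde f$. By the Hölder continuity of Oseledets spaces [BP07, §5.3], there are $\gamma>0$ and a tempered $\ell$ with
$$d(\tilde y,\tilde y')\le\ell(y)\ell(y')\,d(y,y')^\gamma.\tag{3.1}$$
Fix $c_0>0$ with $\operatorname{Lip}(f^{\pm1})^{c_0}\le e^{1/2}$. It does not depend on $J$.

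**Lemma 3.1.** *Given integers $J,w\ge1$, there are $k$, $\lambda'>0$, a measurable family of finite-dimensional Euclidean spaces $\mathcal P^u_y$, and linear maps $\mathsf T_y:C^\infty(\tilde M)\to\mathcal P^u_y$ depending only on the $k$-jet at $\tilde y$, with the following properties.*

*(a) $\mathcal P_y^u$ is a space of functions on $\xi^u(y)$, modulo constants and null sets. As a space it depends only on the atom. We normalize its elements to vanish at $y$.*

*(b) The map $h\mapsto h\circ f^{-1}$ is an isomorphism $\mathcal P^u_y\to\mathcal P^u_{fy}$. There is an invariant orthogonal splitting by weights $\chi\in(0,w]$. On the part of weight $\chi$, norms are multiplied by a factor in $[e^{-\chi-1},e^{-\lambda'}]$.*

*(c) Let $\mathsf T_y^v$ be the part of $\mathsf T_y$ of weight at most $v$, where $1\le v\le w$. For $y\in\Lambda$ and $\mu_y^u$-almost every $b\in\Lambda\cap W^u_{loc}(y)$ with $d(b,y)\le r$,*
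$$|\Theta(\tilde b)-\Theta(\tilde y)-(\mathsf T^v_y\Theta)(b)|\le Cr^{c_0v}\|\Theta\|_{C^{k+1}}.$$

*Proof.* Choose $k$ with $k\gamma\lambda>w+1$ and $k\gamma>2c_0w+2$. Consider the $k$-jets $\phi$ at $\tilde y$ of functions on $\tilde M$ vanishing at $\tilde y$. Represent them by polynomials in normal coordinates, multiplied by a fixed cutoff. Let $\phi_n$ be the image of $\phi$ at time $n\in\mathbb Z$ under the push-forward cocycle. Taylor's formula gives
$$|\phi_{n+1}(\tilde f^{n+1}\tilde b)-\phi_n(\tilde f^n\tilde b)|\le C\|\phi_n\|\,d(\tilde f^n\tilde b,\tilde f^n\tilde y)^k.\tag{3.2}$$
Call the Oseledets spaces with exponent at least $-w$ *slow*, and the others *fast*. For slow $\phi$ and regular $b\in W^u(y)$, (3.1) and (3.2) show that
$$\hat\phi(b)=\lim_{n\to\infty}\phi_{-n}(\tilde f^{-n}\tilde b)$$
exists. It vanishes if $\phi$ has nonnegative exponent.

We claim that the space spanned by the constants and the $\hat\phi$ is unchanged when $y$ is replaced by a regular $y'\in W^u(y)$. Expand $\phi_{-n}$ at $\tilde f^{-n}\tilde y'$ into a constant, a slow part, a fast part and a remainder. Each has size at most $e^{(w+o(1))n}$. Evaluate at $\tilde f^{-n}\tilde b$. The remainder tends to $0$. By (3.2), the slow part differs by $o(1)$ from the corresponding function with a hat. Choose $w'\in(w,w+1)$ such that all fast exponents are below $-w'$. Pushing the fast part forward $n$ times and using (3.2), we bound its value by $e^{(w-w'+o(1))n}$. So $\hat\phi$ is a pointwise limit from the finite-dimensional space attached to $y'$, and belongs to that space. The claim follows.

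Let $\mathcal N_y$ consist of the slow $\phi$ for which $\hat\phi$ is almost everywhere constant on $\xi^u(y)$. By the claim, for almost every $y$ that constant is $\hat\phi(y)=0$. Since $\xi^u(fy)\subset f\xi^u(y)$, the cocycle maps $\mathcal N_y$ into $\mathcal N_{fy}$. By recurrence the two dimensions agree. Let $\mathcal P_y^u$ be the quotient of the slow space by $\mathcal N_y$, with a Lyapunov norm. Its weights are the negatives of its exponents. Let $\mathsf T_y\Theta$ be the class of the slow part of the jet of $\Theta-\Theta(\tilde y)$. This proves (a) and (b).

For (c), summing (3.2) over negative times gives $|\hat\phi(b)-\phi(\tilde b)|\le Cr^{k\gamma}\|\phi\|$ for slow $\phi$. If $\phi$ has exponents below $-v$, sum (3.2) over $0\le n\le c_0\log(1/r)$. During these times the orbits of $b$ and $y$ are $Cr^{1/2}$-close. We obtain $|\phi(\tilde b)|\le Cr^{c_0v}\|\phi\|$. Together with Taylor's formula this gives (c). ∎

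For $x\in\Lambda$, let $\Lambda_x^u$ be the conull subset of $\Lambda\cap\xi^u(x)\cap W^u_{loc}(x)$ on which (c) holds with $y=x$, for all integer parameters. We include $x$ in it. Define $\Lambda_x^s$ in the same way.

### 3.2 Aperiodicity

For $a\in\xi^s(x)$ and $b\in\xi^u(y)$, let $\Xi(a,b)\in(\mathcal P_x^s\otimes\mathcal P_y^u)^*$ be evaluation at $(a,b)$.

**Lemma 3.2.** *There are $c_1>0$ and a set $\Gamma$ with $\mu(\Gamma)>0.9$ such that the following holds. For $x,y\in\Gamma$, the laws of $\|\Xi\|$ under $\mu_x^s\times\mu_y^u$ form a tight family, and*
$$\mathbb E|e^{i\beta(a,b)}-1|^2\ge c_1\min\{1,\|\beta\|^2\}\qquad\text{for all }\beta\in\mathcal P^s_x\otimes\mathcal P^u_y.\tag{3.3}$$

*Proof.* Tightness follows from Egorov's theorem. Since $|e^{ijt}-1|\le j|e^{it}-1|$, it suffices to prove (3.3) for large $\|\beta\|$.

Let $\Gamma_0$ be the set of $y$ with the following property, and its stable analogue. On the set $E_y\subset\xi^u(y)$ where evaluation has norm at most $R_0$, we have $\int_{E_y} h^2\,d\mu_y^u\ge R_0^{-1}\|h\|^2$ for all $h\in\mathcal P^u_y$. Then $\mu(\Gamma_0)\to1$ as $R_0\to\infty$. For $x,y\in\Gamma_0$ and $\|\beta\|\le R_0^{-2}$, we have $|\beta|\le1$ on $E_x\times E_y$. Hence
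$$\mathbb E|e^{i\beta}-1|^2\ge\tfrac12R_0^{-2}\|\beta\|^2.\tag{3.4}$$

Let $\eta>0$ be small in terms of $w$ and $\lambda'$, and fix $R_0$ with $\mu(\Gamma_0)>1-\eta/2$. Call $b_0\in\xi^u(y)$ *good* if two conditions hold. First, the norms at $b_0$ and $y$ are $R_1$-equivalent. Second, for every $n\ge R_1$, at most $\eta n$ of the first $n$ iterates of $b_0$ lie outside $\Gamma_0$. Use backward iterates on stable leaves. For large $R_1$, we may choose $\Gamma$ so that good points have conditional probability at least $1/2$.

Fix good $a_0,b_0$. Let $\varphi(m,n)$ be the logarithm of the norm of $\beta$ transported to $(f^{-m}a_0,f^nb_0)$. A step in either variable decreases $\varphi$ by an amount in $[\lambda',w+1]$. Put $\tau=-2\log R_0$ and $m_*=\lfloor(\varphi(0,0)-\tau)/(w+1)\rfloor$. This number is large when $\|\beta\|$ is large.

For $0\le m<m_*$, let $n(m)$ be the first $n$ with $\varphi(m,n)\le\tau$. Then $\varphi(m,n(m))\ge\tau-w-1$. For some $C_1=C_1(w,\lambda')$, we have $n(m)<C_1m_*$, and the map $m\mapsto n(m)$ is at most $C_1$-to-one. If $\eta(1+C_1^2)<1$, there is therefore an $m$ for which both $f^{-m}a_0$ and $f^{n(m)}b_0$ lie in $\Gamma_0$.

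The representative of $\beta$ normalized at $(a_0,b_0)$ is
$$\beta'=\beta(a,b)-\beta(a_0,b)-\beta(a,b_0)+\beta(a_0,b_0).$$
By (3.4), the mean of $|e^{i\beta'}-1|$ over $\xi_m^s(a_0)\times\xi^u_{n(m)}(b_0)$ is bounded below. This mean is at most four times the two-parameter martingale maximal function of $|e^{i\beta}-1|$ at $(a_0,b_0)$. So the maximal function is bounded below with probability at least $1/4$. Doob's $L^2$ inequality, applied in each variable, gives (3.3). ∎

A sequence of random vectors $\Xi$ in $\mathbb R^q$ is *aperiodic* if it is tight and, along every subsequence, $e^{i\ell\cdot\Xi}\to1$ in probability forces $\ell\to0$. Lemma 3.2 supplies such sequences. Tensor products of independent aperiodic sequences are aperiodic, by Fubini's theorem applied one factor at a time. We also note a consequence of (3.3):

**(3.5)** If $|\beta(a,b)|\le1$ with probability at least $1-c_1/8$, then $\|\beta\|\le C$.

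## 4. Loops and trapping manifolds

### 4.1 The Lie algebra of loops

For $a,b\in\Lambda\cap B$, the intersection $\Sigma_{ab}=\Sigma_a^-\cap\Sigma_b^+$ is a graph over the coordinate $c$. We identify it with a ball in the center space. The leaves of $\Sigma_b^+$ give holonomies $\Sigma_{ab}\to\Sigma_{a'b}$, and the leaves of $\Sigma_a^-$ give holonomies $\Sigma_{ab}\to\Sigma_{ab'}$. These maps have bounded derivatives of every order. On $B$ they satisfy
$$|h-\mathrm{id}|\le Cr^{1+\alpha},\qquad |Dh-I|\le Cr^\alpha.\tag{4.1}$$
Given a base pair $(a_0,b_0)$, define the *loop*
$$g_{ab}:\Sigma_{a_0b_0}\to\Sigma_{ab_0}\to\Sigma_{ab}\to\Sigma_{a_0b}\to\Sigma_{a_0b_0}.$$
It is the identity if $a=a_0$ or $b=b_0$.

Call a vector field *small* if, after rescaling $B$ to unit size, it is $O(r^\alpha)$ in every $C^k$ norm. By (4.1), $g_{ab}-\mathrm{id}$ is small. Define the truncated logarithm
$$X^K_{ab}=\sum_{j=1}^K\frac{(-1)^{j-1}}j\,(g_{ab}^*-1)^j\,c ,$$
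where $g^*\phi=\phi\circ g$. It is a fixed linear combination of iterates of $g_{ab}$, and it is small. The formal logarithm of an algebra automorphism is a derivation. Hence, for $K'\ge K$ and in every rescaled $C^k$ norm,
$$g_{ab}=\exp X_{ab}^K+O(r^{\alpha K}),\qquad X^{K'}_{ab}=X_{ab}^K+O(r^{\alpha K}).\tag{4.2}$$
Let $\mathcal V_{J_1}$ be the space of polynomial vector fields of degree at most $J_1$. Write $j^{J_1}$ for the Taylor polynomial at $0$.

**Lemma 4.1.** *Given $J_1,K,w$, choose $J$ large. For $x$ near $x_*\in\Lambda$ and $a_0,b_0\in\Lambda\cap B$, there is a linear map*
$$\mathbf Z:(\mathcal P_{a_0}^s\otimes\mathcal P^u_{b_0})^*\to\mathcal V_{J_1},$$
*continuous in $(x,a_0,b_0)$, with the following property. For $a\in\Lambda^s_{a_0}\cap B$, $b\in\Lambda^u_{b_0}\cap B$ and integers $1\le v\le w$,*
$$j^{J_1}X_{ab}^K=\mathbf Z(\Xi^v(a,b))+O(r^{c_0v}).\tag{4.3}$$
*Here $\Xi^v$ is the part of $\Xi$ of weight at most $v$ in both factors.*

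*Proof.* By Lemma 2.1, restriction of jets to $\Sigma_b^+$ is equivariant and tempered. The cocycle on the restricted jets has nonnegative exponents. Modulo functions of $c_b$, it has positive exponents. Thus jets in $F_b^{<0}$ vanish on $\Sigma_b^+$, and jets in $F_b^{\le0}$ restrict to functions of $c_b$. Their differentials span the annihilators of $E^s\oplus E^c$ and of $E^s$, respectively.

Choose jets in these two spaces at $x_*$ with differentials $du$ and $dc$. Extend them to smooth sections of the tautological bundles near $\tilde x_*$. Their zero sets and level sets define a foliated plaque that depends smoothly on a point of $\tilde M$. At $\tilde b$ it agrees with $\Sigma_b^+$ to order $J$. Do the same for $\Sigma^-_a$.

Forming the loop from these plaques gives
$$j^{J_1}X^K_{ab}=\Theta(\tilde a,\tilde b)+O(r^{J-J_1}).$$
The function $\Theta$ is smooth, depends continuously on $(x,a_0,b_0)$, and vanishes when $\tilde a=\tilde a_0$ or $\tilde b=\tilde b_0$. Put $\mathbf Z=(\mathsf T_{a_0}\otimes\mathsf T_{b_0})\Theta$ and apply Lemma 3.1(c) in each variable. ∎

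Now take $a_0=b_0=x$. Let $\mathcal O_t$ be the space of linear functionals $\ell$ on finite jets of vector fields at $0$ such that, for all large $K$,
$$\ell(X^K_{ab})=O(r^t)\quad\text{uniformly for }a\in\Lambda_x^s\cap B,\ b\in\Lambda_x^u\cap B .$$
Let $\mathfrak g_x$ be the Lie algebra of formal vector fields generated by the annihilators $\mathcal O_t^\perp$, $t\in\mathbb N$.

The formal version of Nagano's theorem [Na66] gives a formal submanifold through $0$, with tangent space $\mathfrak g_x(0)$, to which all of $\mathfrak g_x$ is tangent. To recall the proof, straighten a nonvanishing field to $\partial_1$. The module generated by $\mathfrak g_x$ is stable under $\partial_1$, so it has generators independent of the first variable. Now induct on the dimension.

Realize this formal submanifold by a smooth one, $L_x=\{\rho=0\}$. Each Taylor coefficient of $(Y\rho)|_{L_x}$ is a functional of $Y$ that kills every $\mathcal O_t^\perp$. It therefore belongs to every $\mathcal O_t$. By (4.2) and Gronwall's inequality, we conclude:

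**(4.4)** For $a\in\Lambda^s_x\cap B$ and $b\in\Lambda_x^u\cap B$, the loop $g_{ab}$ preserves $L_x$ in $B$ up to $O(r^\infty)$.

### 4.2 The trapping manifold

Transport $L_x$ to $\Sigma_{xb}$, and let $\mathcal F_b^+$ be the union of the leaves of $\Sigma_b^+$ through its image. Define $\mathcal F_a^-\subset\Sigma_a^-$ in the same way, using $\Sigma_{ax}$. By (4.4), the traces of $\mathcal F^-_a$ and $\mathcal F^+_b$ on $\Sigma_{ab}$ agree up to $O(r^\infty)$.

**Proposition 4.2.** *For almost every $x\in\Lambda$ there is a $C^\infty$ submanifold $A_x$, tangent to $E^s\oplus T_0L_x\oplus E^u$, with the following properties. Inside $B$ it contains all $\mathcal F_a^-$ and $\mathcal F^+_b$, for $a\in\Lambda^s_x\cap B$ and $b\in\Lambda_x^u\cap B$, up to $O(r^\infty)$. It traps at $x$.*

*Proof.* We may assume that $\Lambda_x^s$ and $\Lambda^u_x$ have density one at $x$. Split $c=(t,z)$ so that $T_0L_x=\{z=0\}$, and rescale $B$ to unit size. Then $\mathcal F_b^+$ is a graph over $(s,t)$ on which $u=u(b)+O(r^\alpha)$. Likewise $\mathcal F_a^-$ is a graph over $(t,u)$ on which $s=s(a)+O(r^\alpha)$. These graphs are polynomial of degree $k$ up to $O(r^k)$, for every $k$.

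We construct polynomials $\Pi_k(s,t,u)$, with degree and coefficients bounded independently of $r$, such that $z-\Pi_k=O(r^{k\alpha})$ on all these graphs. Start with $\Pi_0=0$. Given $\Pi_k$, put $e=r^{-k\alpha}(z-\Pi_k)$. Up to $O(r^\alpha)$, the function $e$ is a bounded polynomial $p_b(s,t)$ on $\mathcal F_b^+$ and a bounded polynomial $q_a(t,u)$ on $\mathcal F_a^-$, both of bounded degree. Since the traces agree,
$$p_b(s(a),t)=q_a(t,u(b))+O(r^\alpha).$$
By (E1), choose interpolation nodes $s(a_i)$, with $a_i\in\Lambda_x^s$, whose Lagrange basis $l_i$ is bounded. Put $\Pi=\sum_il_i(s)q_{a_i}(t,u)$. Then $e-\Pi=O(r^\alpha)$ on each $\mathcal F_b^+$. It follows that $q_a(t,u(b))=\Pi(s(a),t,u(b))+O(r^\alpha)$ for all $b$. By (E1), $e-\Pi=O(r^\alpha)$ on each $\mathcal F_a^-$ as well. Set $\Pi_{k+1}=\Pi_k+r^{k\alpha}\Pi$.

Undo the rescaling. For each $N$ we have polynomials that approximate the graphs to accuracy $r^N$. By (E1), their coefficients of degree $j$ at scales $r$ and $r/2$ differ by $O(r^{N-j})$. Those of degree less than $N$ therefore converge, and the limiting polynomial approximates the graphs to accuracy $r^{N-1}$. By (E1) again, the limits are compatible as $N$ varies. Their Borel sum has graph $A_x$.

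For almost every $x\in\Lambda$, the first $k$ vertices of the walk lie in $\Lambda$ with probability tending to one. This follows by induction on $k$: make the convergence uniform on a large subset by Egorov's theorem, and use the leafwise density points of that subset.

Suppose that $x_i\in\Lambda$ shares its backward slab with some $a\in\Lambda_x^s$ and is $C\delta$-close to $\mathcal F_a^-$. This holds for $i=0$ with $a=x$. By Lemma 2.2, the next unstable leg is $C\delta$-close to $\mathcal F_a^-$. By (2.2), with probability $1-o(1)$ its endpoint shares its forward slab with some $b\in\Lambda_x^u$. The endpoint is then $C\delta$-close to $\Sigma_{ab}$, and hence to $\mathcal F_b^+$. Stable legs are symmetric. Thus $d(x_k,A_x)\le C\delta$ with probability $1-o(1)$. Since $T$ is arbitrary, $A_x$ traps. ∎

All these constructions can be made measurably in $x$. We may therefore cover almost all of $\Lambda$ by countably many disjoint compact sets $G$ with the following properties.

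- **(G1)** The dimension $d_A$ of $A_x$ is constant. There are fixed $t,l_0$ such that $\mathfrak g_x(0)$ is spanned by right-nested brackets, of length at most $l_0$, of elements of $\mathcal O_t^\perp$.
- **(G2)** $L_x$ and $A_x$ vary continuously in $C^\infty$. The estimates $O(r^\infty)$ above are uniform.
- **(G3)** Uniformly in $x\in G$, the atom $\xi^u(x)$ is a neighborhood of $x$, the set $\Lambda_x^u$ has density one at $x$, and $x$ is a Lebesgue point of the density of $\mu_x^u$. The value of the density there is bounded above and below. The same holds for stable leaves.
- **(G4)** $G$ lies over one chart of $M$. There is a linear projection $\pi$ to $\mathbb R^{d_A}$ in this chart over which each $A_x$ is the graph of a map $F_x$. The local stable leaves are graphs over one fixed subspace, and so are the local unstable leaves.

Fix such a set $G$.

## 5. Coherence and a Poincaré inequality

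### 5.1 Generating vector fields

Put $n_0=\lceil2\lambda^{-1}\log(1/r)\rceil$. A *window* at $x\in G$ consists of points $a_0\in\Lambda_x^s\cap B$, $b_0\in\Lambda_x^u\cap B$ and times $m,n\in[n_0,2n_0]$ with $f^{-m}a_0,f^nb_0\in\Gamma$. In a window, $(a,b)$ is drawn from the product of the conditional measures on $\xi_m^s(a_0)\times\xi_n^u(b_0)$. Loops are based at $(a_0,b_0)$.

**Lemma 5.1.** *Fix $\eta>0$ and let $r$ be small. Suppose that a property of pairs holds with $\mathsf m_x^s\times\mathsf m_x^u$-probability at least $1-\eta$. Then there is a window in which $(a_0,b_0),(a,b_0),(a_0,b),(a,b)$ all have the property with probability at least $1-20\eta$.*

*Proof.* Draw $b_0$ from the normalization of $\chi_0(u/r)\mu_x^u$. By (G3), its law is $o(1)$-close to $\mathsf m_x^u$ in total variation. The same holds for $b$, since $\xi_n^u(b_0)$ has diameter $O(r^2)$ for $b_0\in\Lambda$.

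For $b_0\in\Lambda$, at least three quarters of the times in $[n_0,2n_0]$ are visits to $\Gamma$. So there is one $n$ for which $b_0\in\Lambda^u_x$ and $f^nb_0\in\Gamma$ with probability at least $1/2$. Choose $m$ similarly. Conditioned on both events, some pair fails with probability at most $16\eta+o(1)$. Choose $(a_0,b_0)$ that does at least as well as this average. ∎

In a window, identify $(\mathcal P_{a_0}^s\otimes\mathcal P_{b_0}^u)^*$ with $\mathbb R^q$ using the norms at $f^{-m}a_0$ and $f^nb_0$. Write $\mathbf L:\mathbb R^q\to\mathcal V_{J_1}$ for $\mathbf Z$ in these coordinates. Lemma 3.2 applies to the random vector $\Xi=\Xi(a,b)$.

**Lemma 5.2.** *There is an integer $N_0\ge1$, depending only on $G$, with the following property. For every $S$, the parameters $J_1,K,w,J$ can be chosen so that in every window with small $r$:*

*(a) $g_{ab}=\exp\mathbf L(\Xi)+O(r^S)$ on $B$, for almost all $a,b\in\Lambda$;*

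*(b) there are bounded $Y_j'\in\mathcal V_{J_1}$ such that each $r^{N_0}Y'_j$ is the image under $\mathbf L$ of a vector of norm at most $1$;*

*(c) certain right-nested brackets $Z_i$ of the $Y'_j$, of length at most $l_0$, have uniformly independent values at $0$. These values span a space $V'$ of dimension $\dim L_x$, as close to $T_0L_x$ as we prescribe.*

*If $a,b\in\Lambda$ with probability at least $1-c_1/8$, then $\mathbf L$ maps the unit ball to small fields.*

*Proof.* Put $v=\lceil t/c_0\rceil$, with $t$ from (G1). We may assume that $S\ge c_0v+2$. Choose $J_1\ge S+l_0$, $\alpha K\ge J_1+S$ and $c_0w\ge S$. Then (4.2) and (4.3) give (a). They also show that $\mathbf L(\Xi)$ is small when $a,b\in\Lambda$, so the last assertion follows from (3.5).

Fix $x_*\in G$, and choose $Y_j\in\mathcal O_t^\perp$ at $x_*$ whose brackets give a basis of $\mathfrak g_{x_*}(0)$. Consider $\mathbf Z$ at $x=a_0=b_0=x_*$. Suppose that a functional $\ell$ on $\mathcal V_{J_1}$ kills the image of the part of weight at most $v$. Then $\ell\in\mathcal O_t$ by (4.2) and (4.3), so $\ell(Y_j)=0$. Consequently $j^{J_1}Y_j=\mathbf Z(\theta_j)$ for some $\theta_j$ of weight at most $v$.

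Extend the $\theta_j$ continuously to nearby base pairs, keeping this bound on the weight, and put $Y_j'=\mathbf Z(\theta_j)$. By continuity, (c) holds for $x$ near $x_*$ and small $r$. By Lemma 3.1(b), the norm of $\theta_j$ in the window is at most $Ce^{(v+1)(m+n)}$. This is at most $r^{-N_0}$ for $N_0=\lceil9(v+1)/\lambda\rceil$ and small $r$. Finally, cover $G$ by finitely many such neighborhoods. ∎

The essential point is that $N_0$ does not depend on the accuracy $S$.

### 5.2 Coherence along leaves

**Proposition 5.3.** *Let $x,y\in G$, with $y\in\Lambda_x^u\cup\Lambda_x^s$ and $d(x,y)\le r$. Then $F_x-F_y=O(r^\infty)$ on $\pi(B)$, uniformly in $x$ and $y$.*

*Proof.* Assume that $y\in\Lambda_x^u$. Fix $S$ and choose $T$ with $\delta\le r^S$. Call $a\in\Lambda_y^s$ *shared* if its backward slab contains a point of $\Lambda_x^s\cap B$. Define shared $b\in\Lambda_y^u$ symmetrically. By (2.2), the grid can be chosen so that shared points have proportion $1-o(1)$.

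By Lemma 2.2, the foliated plaque at a shared point agrees up to $O(r^S)$ with the plaque at the corresponding point on the leaf of $x$. So the plaques at shared points carry two systems of submanifolds $\mathcal F^\pm$, one coming from $x$ and one from $y$. In each system the traces agree up to $O(r^S)$.

By Lemma 5.1, choose a window at $y$ in which $a_0,b_0$ are shared, and $a,b$ are shared with probability close to one. The two systems give submanifolds $L',L''\subset\Sigma_{a_0b_0}$ of the same dimension. Both are preserved up to $O(r^S)$ by loops with shared corners.

They also have a common point $z$, up to $O(r^S)$. Indeed, $y$ lies on the submanifold $\mathcal F_y^+$ of both systems, up to $O(r^\infty)$. So does $a_0\in W^s(y)$. Hence the leaf of $\Sigma_{a_0}^-$ through $a_0$ lies in both systems, up to $O(r^S)$. Take its intersection with $\Sigma_{a_0b_0}$.

Write $L'=\{\rho=0\}$ and let $z'\in L'\cap B$. For shared $a,b$, the function $\tau\mapsto\rho(\exp(\tau\mathbf L(\Xi))z')$ is $O(r^S)$ at $\tau=0,\dots,K$. Its $K$th derivative is $O(r^{\alpha K})$. By interpolation its derivative at $0$ is $O(r^S)$. Now (3.5) and Lemma 5.2(b) give $Y_j'\rho=O(r^{S-N_0})$ on $L'\cap B$. By (E2),
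$$Z_i\rho=O(r^{S'})\ \text{ on }L'\cap B,\qquad S'=S-N_0-l_0 .$$
The same holds for $L''$. By Lemma 5.2(c), both $L'$ and $L''$ agree with $\{\exp(\sum\tau_iZ_i)z\}$ up to $O(r^{S'})$.

It follows that the two submanifolds $\mathcal F_b^+$ agree to this accuracy for every shared $b$. One lies on $A_x$ and the other on $A_y$, up to $O(r^S)$. Applying (E1) to a Taylor polynomial of $F_x-F_y$ gives $F_x-F_y=O(r^{S'})$ on $\pi(B)$. Since $S$ is arbitrary, we are done. ∎

### 5.3 The Poincaré inequality

Put
$$N=l_0N_0+2,\qquad \epsilon=r^N,\qquad\kappa=\alpha/3,$$
and apply Lemma 5.2 with $S=N+2$. Norms of functions are $L^2$ norms on the center space, and $\tau_v$ denotes translation by $v$.

**Lemma 5.4.** *Consider a sequence of windows with $r\to0$ in which $a,b\in\Lambda$ with probability tending to one. Let $\psi$ be supported in $B$, with $\|\psi\|=1$ and $\|\nabla\psi\|\le r^{-N-1}$. If $\|\psi\circ g_{ab}-\psi\|\to0$ in probability, then*
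$$\sup_{|\tau|\le r^{N-1}}\|\psi\circ\exp(\tau Z_i)-\psi\|\to0.$$

*Proof.* Define
$$\mathbf L_j(\zeta_1\otimes\dots\otimes\zeta_j)=[\mathbf L\zeta_1,[\dots,\mathbf L\zeta_j]],\qquad \Psi_j(\zeta)=\psi\circ\exp\mathbf L_j(\zeta).$$
We prove by downward induction on $j$ that $\Psi_j\to\psi$ uniformly on bounded sets. By Lemma 5.2(b), this implies the lemma.

Composition with the maps involved changes norms by a factor $1+o(1)$. Changing a map by $O(r^{N+2})$ changes its composite with $\psi$ by $o(1)$. Since the fields are small, the claim is immediate when $\alpha j\ge N+2$. For the same reason, the Baker–Campbell–Hausdorff formula may be truncated at that length.

Assume the claim for all lengths greater than $j$. The truncated formula gives
$$\|\Psi_j(\zeta+\zeta')-\Psi_j(\zeta)\|=\|\Psi_j(\zeta')-\psi\|+o(1)\tag{5.1}$$
uniformly on bounded sets. It also shows that an iterated commutator of $j$ independent loops is $\exp\mathbf L_j(\pm\Xi_j)$ modulo higher terms, where $\Xi_j$ is a tensor product of $j$ independent copies of $\Xi$. These commutators fix $\psi$ asymptotically. Hence $\Psi_j(\Xi_j)-\psi\to0$ in probability.

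Let $\Phi_l(\zeta)=k_l\,\chi_0(\zeta/l)\Psi_j(\zeta)$, where $k_l$ normalizes the cutoff in $L^2(d\zeta)$. By (5.1) and tightness,
$$\lim_{l\to\infty}\limsup_{r\to0}\ \mathbb E\int\|\Phi_l(\zeta+\Xi_j)-\Phi_l(\zeta)\|^2d\zeta=0.$$
By aperiodicity, for each $\eta>0$ the quantity $\mathbb E|e^{i\ell\cdot\Xi_j}-1|^2$ is bounded below for $|\ell|\ge\eta$ and small $r$. Plancherel's theorem for Hilbert-valued functions shows that the Fourier transform of $\Phi_l$ concentrates near $0$. Thus
$$\lim_{l\to\infty}\limsup_{r\to0}\ \sup_{|\zeta'|\le1}\int\|\Phi_l(\zeta+\zeta')-\Phi_l(\zeta)\|^2d\zeta=0.$$
A second use of (5.1) completes the induction. ∎

**Proposition 5.5.** *There is $\eta>0$ such that the following holds in every window with small $r$. Let $\phi$ be supported in $B$, with $\|\phi\|\le1$ and $\|\nabla\phi\|\le C/\epsilon$. Suppose that, with probability at least $1-\eta$, we have $a,b\in\Lambda$ and $\|\phi\circ g_{ab}-\phi\|\le\Delta$. Then*
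$$\|\tau_v\phi-\phi\|\le C(\Delta+r^{\kappa/2})\qquad\text{for }v\in V',\ |v|\le\epsilon r^{-\kappa}.$$

*Proof.* By Lemma 5.4 and a contradiction argument, there is $\eta>0$ with the following property. If $a,b\in\Lambda$ and $\|\psi\circ g_{ab}-\psi\|\le\eta$ with probability at least $1-\eta$, and $r$ is small, then the supremum in Lemma 5.4 is at most $1/4$.

Let $v=\tau Z_i(0)$ with $|v|\le C\epsilon r^{-2\kappa}$, and put $\psi=(\tau_v-1)\phi$. By (4.1), loops commute with $\tau_v$ up to a displacement $Cr^\alpha|v|$. So, with probability at least $1-\eta$,
$$\|\psi\circ g_{ab}-\psi\|\le\Delta':=2\Delta+Cr^{\kappa}.$$
If $\|\psi\|\ge\Delta'/\eta$, the first paragraph applies to $\psi/\|\psi\|$. On $B$, the map $\exp(\tau Z_i)$ differs from translation by $v$ by $O(r|v|)$. So, whether or not $\|\psi\|\ge\Delta'/\eta$,
$$\|(\tau_v-1)^2\phi\|\le\tfrac12\|(\tau_v-1)\phi\|+C\Delta'.$$
We now argue as in Marchaud's inequality. Since $\tau_{2v}-1=2(\tau_v-1)+(\tau_v-1)^2$,
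$$\|(\tau_v-1)\phi\|\le\tfrac23\|(\tau_{2v}-1)\phi\|+C\Delta'.$$
Starting from $|v|\le C\epsilon r^{-\kappa}$, iterate this $\lfloor\kappa\log_2(1/r)\rfloor$ times. This proves the estimate in the directions $Z_i(0)$, which form a uniform basis of $V'$. ∎

## 6. From leafwise to central regularity

The Hellinger distance is defined by $\mathsf H(\nu,\nu')^2=\int(\sqrt{d\nu}-\sqrt{d\nu'})^2$. It decreases under Markov kernels and under multiplication by functions with values in $[0,1]$. Its square is subadditive and is bounded by the total variation distance. Let $\varphi_\sigma$ be a mollifier at scale $\sigma$ that is the square of a smooth function.

Let $\nu$ be a restriction of $\mu_x^{\mathcal H}|_G$ to a Borel set. For a typical atom, $\mu_x^{\mathcal H}$ has the same leafwise conditional measures as $\mu$. By (G3),
$$\nu=\int\rho_D\,\mathrm{Leb}_D\,d\hat\nu(D),$$
where $D$ ranges over local unstable leaves of points of $G$, the measure $\hat\nu$ is finite, and the densities $\rho_D$ are bounded. There is a similar stable representation. We keep these representations when we restrict $\nu$ further.

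Parametrize the leaves as in (G4). Let $\rho_{D,\sigma}$ be the average of $\rho_D$ on dyadic *leaf cubes* of side comparable to $\sigma$. Let $\nu^u_\sigma$ and $\nu^s_\sigma$ be the resulting measures.

Choose $T$ with $\delta\le\epsilon r$. Then choose $T'$ so that $r^{T'}\le\epsilon r$, and so that points at distance $Cr^{T'}$ remain $r$-close for $|i|\le n_r$. Define
$$e(\nu,r)=\sum_{s,u}\iint\bigl(\sqrt{\rho_{D,r^{1/2}}}-\sqrt{\rho_{D,r^{T'}}}\bigr)^2d\mathrm{Leb}_D\,d\hat\nu .$$
We have $(\sqrt p-\sqrt q)^2\le p\log(p/q)-p+q$. So each of the two terms is bounded by an increment of the bounded monotone function $\sigma\mapsto\iint\rho_{D,\sigma}\log\rho_{D,\sigma}$. These increments telescope, and therefore
$$\sum_je(\nu,r_j)<\infty\qquad\text{if }r_j=\exp(-\Upsilon^j),\ \Upsilon>1.\tag{6.1}$$

**Proposition 6.1.** *Let $\bar\nu=\pi_*\nu*\varphi_{\epsilon_1}$, where $\epsilon_1=\epsilon r^{-\kappa/2}$. For small $r$ and $|v|\le\epsilon r^{-\kappa}$,*
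$$\mathsf H(\tau_v\bar\nu,\bar\nu)^2\le C\bigl(e(\nu,r)+r^{\kappa/2}|\nu|\bigr),$$
*where $|\nu|$ is the total mass. The constants do not depend on $\nu$.*

*Proof.* **Step 1: Localization.** Choose a maximal $c'r$-separated set of centers $x$ in the part of $G$ in our fiber, with $c'$ a small constant. The balls $B$ have bounded overlap. For each center let
$$\chi=\chi_0(s/r)\chi_0(c/r)\chi_0(u/r).$$
Take a partition of unity on $G$ by $C/r$-Lipschitz functions, each supported where the corresponding $\chi$ equals $1$.

Fix a center. Let $\mathsf M$ be the sum of the masses in $B$ of $\nu$ and of its four averages. Let $e$ be the sum of three terms:

- the contribution of $B$ to $e(\nu,r)$;
- $r^{\kappa/2}\mathsf M$;
- the mass, for $\nu^s_{r^{1/2}}$ and $\nu^u_{r^{1/2}}$, of the points of $B$ within $Cr$ of the boundary of their leaf cube.

Summed over all centers, $e$ is at most the right side of the proposition. Write $\nu_1\approx\nu_2$ if $\mathsf H(\nu_1,\nu_2)^2=O(e)$.

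In $\chi\nu^u_{r^{1/2}}$, discard the discs that meet the boundary of a leaf cube in $B$, and those on which $\rho_D$ vanishes in $B$. This costs $O(e)$. The remaining discs are $u$-discs, on which $s$ and $c$ vary by $O(r^{1+\alpha})$. Thus there is a measure $\hat\nu^u$ on $u$-discs with
$$\chi\nu^u_{r^{T'}}\approx\chi\nu^u_{r^{1/2}}\approx\nu^u:=\int\mathsf m_D\,d\hat\nu^u(D).\tag{6.2}$$
Define $\nu^s$ in the same way.

**Step 2: Center densities.** Consider the Markov kernel that sends a point to the random grid, its two slabs, and its coordinate $c$ perturbed by noise with law $\varphi_\epsilon$. Moving the point by $Cr^{T'}$ changes the output by $O(r^{1/5})$ in total variation. The measures $\nu^u_{r^{T'}}$ and $\nu^s_{r^{T'}}$ are obtained from $\nu$ by such moves. By (6.2), the images of $\nu^u$ and $\nu^s$ under the kernel are related by $\approx$.

By Markov's inequality, fix a grid for which this remains true, and for which the unsafe points have mass $O(e)$ for $\nu^u,\nu^s$ and mass $O(r^{1/5})$ for $\mathsf m_x^u,\mathsf m_x^s$.

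Discard the $u$-discs with no safe point in $B$. Each remaining one lies, inside $B$, in a single marked backward slab $P$. Let $\hat\nu^u_P$ be the corresponding part of $\hat\nu^u$. Define $\hat\nu^s_Q$ in the same way for marked forward slabs $Q$. Put $p(P)=\mathsf m_x^s(P)$ and $p(Q)=\mathsf m_x^u(Q)$.

Let $a\in P\cap\Lambda\cap B$ and $b\in Q\cap\Lambda\cap B$. By Lemma 2.2, each disc $D$ in $P$ is $C\delta$-close to the leaf $\{c_a=c_a(D(0))\}$ of $\Sigma_a^-$. Send $D$ to the intersection of this leaf with $\Sigma_{ab}$. Let $\upsilon^u_{ab}$ be the image of $\hat\nu^u_P$, and put
$$\psi^u_{ab}=(\upsilon^u_{ab}*\varphi_\epsilon)^{1/2}.$$
Define $\psi^s_{ab}$ from $\hat\nu^s_Q$ in the same way.

The points of $D\cap Q$ are $C\delta$-close to the image of $D$. By (2.1), the image of $\nu^u$ under the kernel has density $p(Q)(\psi^u_{ab})^2$ on the marked pair $(P,Q)$, up to a total $L^1$ error $O(e)$. The error bound is uniform in the choices of $a$ and $b$. The same argument applies to $\nu^s$. Therefore
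$$\sum_{P,Q}\ \sup_{a,b}\bigl\|\sqrt{p(Q)}\,\psi^u_{ab}-\sqrt{p(P)}\,\psi^s_{ab}\bigr\|^2\le Ce.\tag{6.3}$$

The measures $\upsilon^u_{ab}$ and $\upsilon^u_{ab'}$ correspond exactly under the holonomy $h:\Sigma_{ab}\to\Sigma_{ab'}$. By (4.1) and the choice of the mollifier,
$$\|\psi^u_{ab'}\circ h-\psi^u_{ab}\|^2\le Cr^\alpha\|\psi^u_{ab}\|^2,\qquad\|\nabla\psi^u_{ab}\|\le C\epsilon^{-1}\|\psi^u_{ab}\|.\tag{6.4}$$
The stable functions satisfy the analogous estimates.

**Step 3: Loops.** Put $\phi^u_{ab}=p(P)^{-1/2}\psi^u_{ab}$ and $\phi^s_{ab}=p(Q)^{-1/2}\psi^s_{ab}$. Fix a point $a_P\in P\cap\Lambda\cap B$ for each marked $P$. Draw $(a,b)$ from $\mathsf m_x^s\times\mathsf m_x^u$. By (G3), (6.3) and Markov's inequality, with probability at least $1-\eta/20$ we have $a,b\in\Lambda$ and
$$\|\phi^u_{ab}-\phi^s_{ab}\|^2\le Ce,\qquad \|\phi^u_{ab}\|^2+\|\phi^s_{ab}\|^2\le C\mathsf M,$$
$$\sum_P\|\psi^u_{a_Pb}-\sqrt{p(P)}\,\phi^s_{a_Pb}\|^2\le Ce.\tag{6.5}$$

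Choose a window by Lemma 5.1, and put $\phi=\phi^s_{a_0b_0}$. Going around the four corners with (6.4) gives $\|\phi\circ g_{ab}-\phi\|^2\le Ce$ with probability at least $1-\eta$. Proposition 5.5, applied to $\phi/\sqrt{C\mathsf M}$, gives $\|\tau_v\phi-\phi\|^2\le Ce$ for $v\in V'$ with $|v|\le C\epsilon r^{-\kappa}$.

By (4.1) and (6.4), the same estimate holds for every $\phi^s_{a_Pb_0}$. Since $\sum_Pp(P)\le1$, (6.5) at $b=b_0$ now gives
$$\sum_P\|\tau_v\psi^u_{a_Pb_0}-\psi^u_{a_Pb_0}\|^2\le Ce.\tag{6.6}$$

**Step 4: Translations.** Write $\nu_1\sim\nu_2$ if the two measures are joined by a bounded chain of measures of mass $O(\mathsf M)$, in which each link is either $\approx$ or a transport by distance $O(\epsilon)$. By (6.2), $\chi\nu\sim\nu^u$ and $\chi\nu\sim\nu^s$. We show that $\tau_v(\chi\nu)\sim\chi\nu$ for $|v|\le C\epsilon r^{-\kappa}$ in each of three directions.

For $v$ in the $u$-space, the translate of $\mathsf m_D$ differs from $\mathsf m_D$ by a transport $O(r^\alpha|v|)$ and a total variation error $O(|v|/r)$. So $\tau_v\nu^u\sim\nu^u$. The $s$-space is treated using $\nu^s$.

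For $v\in V'$, let $\mathcal K_P$ be the kernel that spreads a point of $\Sigma_{a_Pb_0}$ along its leaf in $\Sigma^-_{a_P}$, with density proportional to $\chi_0(u/r)$. Then
$$\nu^u\sim\sum_P\mathcal K_P\bigl((\psi^u_{a_Pb_0})^2\,dc\bigr).$$
The kernel commutes with $\tau_v$ up to a transport $O(r^\alpha|v|)=O(\epsilon)$. So (6.6) gives $\tau_v\nu^u\sim\nu^u$.

The relation $\sim$ is preserved by multiplication by our partition of unity and by projection. On $B$, the map $\pi$ carries translation by $v$ to translation by $D\pi(v)$, up to $O(r|v|)$. By (G4) and Lemma 5.2(c), $D\pi$ has a bounded right inverse with values in the sum of the three directions. Finally, convolution with $\varphi_{\epsilon_1}$ turns a transport by $O(\epsilon)$ into a total variation error $O(r^{\kappa/2}\mathsf M)$. This proves the local estimate, with bound $Ce$. Sum it over all centers, using the subadditivity of $\mathsf H^2$. ∎

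## 7. Sheets and rigidity

We use the criterion of Kabanov, Liptser and Shiryaev [KLS77] in the following form. Let $\nu,\nu'$ be probability measures, and let $(\mathcal C_j)$ be refining countable partitions that generate the $\sigma$-algebra. Assume that $\nu\ll\nu'$ on each $\mathcal C_j$. If
$$\sum_j\sum_{E\in\mathcal C_j}\nu(E)\,\mathsf H\bigl(\nu(\cdot\mid E)|_{\mathcal C_{j+1}},\ \nu'(\cdot\mid E)|_{\mathcal C_{j+1}}\bigr)^2<\infty,\tag{7.1}$$
then $\nu\ll\nu'$.

**Proposition 7.1.** *For almost every atom of $\mathcal H$, the measure $\nu=\mu_x^{\mathcal H}|_G$ is an integral of sheet measures of dimension $d_A$.*

*Proof.* **Step 1: Labels.** Put
$$\Upsilon=\frac{N-0.6\kappa}{N-0.9\kappa},\qquad r_j=\exp(-\Upsilon^j).$$
Take a random translate of the dyadic system in $\mathbb R^{d_A}$. A *$j$-cube* is a dyadic cube of side comparable to $r_j^{N-0.9\kappa}$. Thus $(j+1)$-cubes have side comparable to $r_j^{N-0.6\kappa}$.

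For $y\in G$, let $I$ be the dyadic cube of side comparable to $r_j^{1/4}$ that contains $\pi(y)$. Take the Taylor coefficients of $F_y$, up to degree $k_j$, at the center of $I$. The *label* $\ell_j(y)$ consists of $I$ and of the cell containing this coefficient vector in a randomly translated grid of mesh $r_j^{k_j}$.

By (G2), Proposition 5.3 and (E2), we may let $k_j\to\infty$ so slowly that the following hold for large $j$.

- The coefficient vector has at most $r_j^{-1/2}$ entries.
- For almost every pair of points of $G$ in one leaf cube of side $r_j^{1/2}$, the coefficient vectors at the same center differ by at most $r_j^{k_j+2}$.
- If $\ell_j(y)=\ell_j(y')$, then $|F_y-F_{y'}|\le r_j^{k_j/6}$ on $I$.

By the Borel–Cantelli lemma and Fubini's theorem, the grids can be fixed so that $\nu$-almost every $y$ satisfies the following for all large $j$.

- $\pi(y)$ is at distance at least $r_j^{1/3}$ from $\partial I$.
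- The coefficient vector is at distance at least $r_j^{k_j+1}$ from the walls of its cell.
- $\pi(y)$ is at distance at least $r_j^{N-0.55\kappa}$ from the walls of the $(j+1)$-cubes.

Splitting $\nu$ into countably many pieces, we may assume that it is carried by a Borel set $E_0$ on which these conditions hold for all $j\ge j_0$, with $j_0$ large. We may also assume that $\pi(E_0)$ lies in one $j_0$-cube. Normalize $\nu$ to be a probability measure.

**Step 2: Absolute continuity.** The labels $\ell_{j_0},\dots,\ell_j$ are almost everywhere constant on the part of $E_0$ in each leaf cube of side $r_j^{1/2}$. Let $\nu_\ell$ range over the restrictions of $\nu$ to the classes of these labels. It follows that
$$\sum_\ell e(\nu_\ell,r_j)=e(\nu,r_j).$$
By the last wall condition, convolution at scale $\epsilon_1$ does not change the mass that $\pi_*\nu_\ell$ gives to any $(j+1)$-cube. Apply Proposition 6.1 to the translations between $(j+1)$-cubes inside one $j$-cube, and average over them. If each $j$-cube $I$ has $q_j$ subcubes $I'$, we obtain
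$$\sum_{\ell}\sum_I\sum_{I'\subset I}\Bigl(\sqrt{\pi_*\nu_\ell(I')}-\sqrt{\pi_*\nu_\ell(I)/q_j}\Bigr)^2\le C\bigl(e(\nu,r_j)+r_j^{\kappa/2}\bigr).\tag{7.2}$$
The right side is summable, by (6.1).

Code a point of $E_0$ by the sequence
$$(j_0\text{-cube},\ \ell_{j_0},\ (j_0+1)\text{-cube},\ \ell_{j_0+1},\dots).$$
The coding is injective: the cubes determine $\pi(y)$, and the labels determine $F_y(\pi(y))$. Define a measure $\nu'$ on codes as follows. Each new cube is chosen uniformly among the subcubes of the preceding one. Each new label is chosen with its conditional law under $\nu$, given all earlier symbols. After a $\nu$-null history, use a dummy label.

The label steps contribute nothing to (7.1), and the cube steps contribute the left side of (7.2). Hence $\nu\ll\nu'$.

**Step 3: Sheets.** We can sample $\nu'$ in another order. First assign labels to all cubes of all generations, from the top down, using the same conditional laws. Call this assignment $\varpi$. Then choose an independent uniform point of the initial cube, and read its code from $\varpi$. Multiplying by $d\nu/d\nu'$ gives a decomposition
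$$\nu=\int\nu_\varpi\,d\varpi,\qquad \pi_*\nu_\varpi\ll\mathrm{Leb}.$$
Here $\nu_\varpi$ is carried by the set $E_\varpi$ of points of $E_0$ whose labels are those assigned by $\varpi$. The map $\pi$ is injective on $E_\varpi$.

Let $y,y'\in E_\varpi$, and suppose that $\sigma=|\pi(y)-\pi(y')|$ is small and positive. Let $j$ be the largest index with $\sigma<r_{j-1}^{N-0.55\kappa}$. Then $\sigma\ge r_j^N$, and the two projections lie in the same $j$-cube. Hence $\ell_j(y)=\ell_j(y')$. Since $k_j\to\infty$, we obtain $F_y-F_{y'}=O(\sigma^\infty)$ on the $\sigma$-ball about $\pi(y)$. By (E2), the same holds for all derivatives.

These are the compatibility conditions of Whitney's extension theorem for the jets of $F_y$ at $\pi(y)$. They are uniform, so they pass to the closure of $\pi(E_\varpi)$. There is therefore a $C^\infty$ graph $A_\varpi\supset E_\varpi$ that is tangent to $A_y$ to infinite order at every $y\in E_\varpi$. By Proposition 4.2, $A_\varpi$ traps at these points. Since $\pi_*\nu_\varpi\ll\mathrm{Leb}$, the measure $\nu_\varpi$ is a sheet measure. ∎

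*Proof of Theorems 1.1, 1.2 and 1.4.* Countably many disjoint sets $G$ cover almost every point. So Proposition 7.1 gives the classification.

If $d_A<\dim M$ for every $G$ of positive measure, extend each $A_x$ locally to a hypersurface. This gives (1).

Otherwise some $G$ of positive measure has $d_A=\dim M$. Then almost every $\mu_x^{\mathcal H}|_G$ is absolutely continuous. The partition $\mathcal H$ is invariant, and the iterates of $G$ cover almost every point. So almost every $\mu_x^{\mathcal H}$ is absolutely continuous.

A fiber carries at most countably many mutually singular absolutely continuous probability measures. Thus the atom $\mathcal H(x)$ has positive fiber measure. This mass is an invariant function of $x$, hence constant, and there are finitely many atoms in each fiber. For a single diffeomorphism, ergodicity shows that the atoms are permuted cyclically. Since $\mathcal H$ is the Pinsker partition, the return map to each atom is a K-automorphism. ∎

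*Proof of Corollary 1.3.* For almost every $x$, the first $k$ vertices of the walk lie, with probability tending to one, in a block on which the given fields take values in $E^s\oplus E^u$. Call a smooth function *negligible* if it is $O(r^\infty)$ in probability at every $x_k$, $k\ge1$. By (E2), the derivatives of a negligible function along the incoming and outgoing legs at $x_k$ are negligible. So the given fields preserve the class of negligible functions.

If a hypersurface $\{\rho=0\}$ traps at $x$, then $\rho$ is negligible. Hence all iterated derivatives of $\rho$ along the given fields vanish at $x$. The bracket condition gives $d\rho(x)=0$, a contradiction. Thus (1) fails, and (2) holds. ∎

## References

[AV10] A. Avila, M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).

[BP07] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

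[BR24] S. Ben Ovadia, F. Rodriguez Hertz, *Neutralized local entropy and dimension bounds for invariant measures*, Int. Math. Res. Not. (2024).

[BEFR25] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method*, arXiv:2502.14042.

[BR17] A. Brown, F. Rodriguez Hertz, *Measure rigidity for random dynamics on surfaces and related skew products*, J. Amer. Math. Soc. 30 (2017).

[BW10] K. Burns, A. Wilkinson, *On the ergodicity of partially hyperbolic systems*, Ann. of Math. 171 (2010).

[DQ26] C. Dong, Q. Qiao, *Finiteness of ergodic measures of maximal entropy for certain skew product systems*, arXiv:2610.34209.

[EPZ23] A. Eskin, R. Potrie, Z. Zhang, *Geometric properties of partially hyperbolic measures and applications to measure rigidity*, arXiv:2302.12981.

[Jo88] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

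[KLS77] Yu. Kabanov, R. Liptser, A. Shiryaev, *On the question of absolute continuity and singularity of probability measures*, Math. USSR-Sb. 33 (1977).

[KS17] B. Kalinin, V. Sadovskaya, *Normal forms for non-uniform contractions*, J. Mod. Dyn. 11 (2017).

[KR10] A. Katok, F. Rodriguez Hertz, *Measure and cocycle rigidity for certain non-uniformly hyperbolic actions of higher rank abelian groups*, J. Mod. Dyn. 4 (2010).

[Ka23] A. Katz, *Measure rigidity of Anosov flows via the factorization method*, Geom. Funct. Anal. 33 (2023).

[Le84] F. Ledrappier, *Propriétés ergodiques des mesures de Sinaï*, Publ. Math. IHÉS 59 (1984).

[LS82] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[LY85] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms. Part I*, Ann. of Math. 122 (1985).

[LQ95] P.-D. Liu, M. Qian, *Smooth Ergodic Theory of Random Dynamical Systems*, Lecture Notes in Math. 1606, Springer, 1995.

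[LiS72] A. Livšic, Ya. Sinai, *On invariant measures compatible with the smooth structure for transitive U-systems*, Soviet Math. Dokl. 13 (1972).

[MT94] G. Margulis, G. Tomanov, *Invariant measures for actions of unipotent groups over local fields on homogeneous spaces*, Invent. Math. 116 (1994).

[MP25] K. Marin, M. Poletti, *Invariance principle in dynamical systems*, arXiv:2512.13862.

[Na66] T. Nagano, *Linear differential systems with singularities and an application to transitive Lie algebras*, J. Math. Soc. Japan 18 (1966).

[Pe77] Ya. Pesin, *Characteristic Lyapunov exponents and smooth ergodic theory*, Russian Math. Surveys 32 (1977).

[TZ23] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).
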